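# Non-universal edge exponents at the surface transition of Ising magnets: a proof for strong surface couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** By means of a convergent fermionic renormalization group, the surface transition of the simple cubic Ising ferromagnet is analyzed for all sufficiently large ratios $r$ of surface to bulk coupling. The surface magnetization is proved to vanish with exponent $1/8$. The edge magnetization is proved to obey a power law without logarithmic factors. Its exponent $\beta_2$ decreases continuously and strictly with the edge and edge–surface couplings, and is given in closed form up to terms of order $r^{-2}$. For unmodified edge couplings that order is calculated as well, giving $\beta_2=1/8-0.1113\,r^{-2}+O(r^{-3})$. The findings are compared to Monte Carlo estimates.

PACS numbers: 05.50.+q, 68.35.Rh, 75.10.Hk

## I. Introduction

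A magnet with strongly enhanced surface couplings orders in two stages. Its faces and edges order at the 'surface transition', and the interior follows at a lower temperature [1]. At the surface transition, the surface and edge magnetizations, $m_1$ and $m_2$, are expected to vanish with exponents $\beta_1=1/8$ and $\beta_2$.

At the ordinary transition, edge exponents depend on the opening angle but not on the couplings [2]. Pleimling and Selke [3] found different behavior at the surface transition. Their Monte Carlo estimates of $\beta_2$, extrapolated from effective exponents, range from 0.095 to 0.244, depending on the couplings near the edge. They explained this by analogy with defect lines in the planar Ising model, solved by Bariev and by McCoy and Perk [4] and generalized in Refs. [5]. Later simulations support that picture [6].

The analogy does not settle the matter. The interior spins generate non-planar multispin interactions of unbounded range, which destroy the exact solution. Because a defect line is marginal, even weak interactions might make its strength drift with the length scale.

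Rigorous work has not yet reached this question. Ge, Li, Mei and Xia [7] recently proved that the surface transition is sharp, and listed its continuity and its exponents in three dimensions as open problems. For weakly non-planar models in two dimensions, fermionic renormalization, going back to Pinson and Spencer, has yielded energy correlations [8,9] and boundary spin correlations [10]. Spins away from a boundary are non-local in the fermions and remained out of reach [11]. Their critical correlations have now been treated by a different method [12], for homogeneous interactions of finite range. That theorem covers neither a defect line nor the spontaneous magnetization.

Here the non-universality of $\beta_2$ is proved in the three-dimensional model itself, for strong surface couplings, and $\beta_1=1/8$ is obtained along the way. The new step is to treat the edge, and the string that represents a spin, exactly at every length scale. As in the X-ray edge problem [13], the end of the string produces a singular fermion mode. There is only one such mode, so the Pauli principle renders it harmless.

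The article is organized as follows. Section II introduces the model, the result and a solvable reference system. Section III sets up the renormalization group. In Section IV, the exponents are derived and compared to simulations. A short summary follows.

## II. Ising model with edges and its fermionic form

### A. Model and result

Consider, as in Ref. [3], $N^3$ spins $S=\pm1$ on a simple cubic lattice, with $N$ even and

$$\mathcal H=-\sum_{\langle ij\rangle}J_{ij}S_iS_j .\tag{1}$$

The boundary conditions are periodic along $z$ and free otherwise. The coupling is $J_e$ along an edge, $J_{es}$ between an edge spin and its neighbors in the faces, $J_s$ on the other surface bonds, and $J_b$ elsewhere. We write $K_a=J_a/k_BT$, $r=J_s/J_b$, $r_e=J_e/J_s$, $r_{es}=J_{es}/J_s$ and $K_c=\frac12\ln(1+\sqrt2)$.

The edge magnetization is defined through long-range order,

$$m_2^2=\limsup_{N\to\infty}\,\langle S_{1,1,0}\,S_{1,1,N/2}\rangle ,\tag{2}$$

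and $m_1$ likewise on the center line of a face. Let $T_s=\sup\{T:m_1>0\}$ and $t=1-T/T_s$. The notation $f\asymp g$ means that $f/g$ stays between two positive constants.

**Theorem.** *Let $(r_e,r_{es})$ range over any compact rectangle in $[0,\infty)\times(0,\infty)$. There is an $r_0$ such that, for $r>r_0$, both magnetizations vanish at $T\ge T_s$, and*

$$m_1\asymp t^{1/8},\qquad m_2\asymp t^{\beta_2}\qquad(t\downarrow0).\tag{3}$$

*The edge exponent is*

$$\beta_2=\frac{2}{\pi^2}\arctan^2\kappa,\qquad \kappa=e^{-2K_c(r_e-1)}\left[\frac{\tanh K_c}{\tanh (K_cr_{es})}\right]^2+R .\tag{4}$$

*The remainder $R$ and its Lipschitz constant in $(r_e,r_{es})$ are $O(r^{-2})$. In particular, $\beta_2$ is continuous and strictly decreasing in $J_e$ and in $J_{es}$. For $J_e=J_{es}=J_s$,*

$$\beta_2=\frac18-\frac{4\sqrt2\,K_c^2}{\pi^2r^2}+O(r^{-3}).\tag{5}$$

The proof ends in Section IV C.

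### B. Elimination of the bulk

Unfold the surface into a square lattice on a torus, with coordinates $(x,z)$ and the edge under study at $x=0$. Put $v=\tanh K_b$.

The high-temperature expansion of the sum over interior spins is a gas of polymers. A polymer of $n$ bonds carries $v^n$ times an even product of surface spins. For small $v$, the logarithm $I$ of that sum has a convergent cluster expansion [14]. The only non-constant term of order $v^2$ at the edge is

$$v^2\sum_z S_{-1,z}S_{1,z},\tag{6}$$

and the terms on a flat face are $O(v^3)$.

Let $n_e=1$ if a domain wall crosses the surface bond $e$, and $n_e=0$ otherwise. The surface spins of a cluster with $n$ bonds can be joined by a surface tree with $O(n)$ bonds. Their product is $\prod(1-2n_e)$ over a subset of that tree. We average over all shortest trees to preserve the lattice symmetries. Then $I=\sum_YI_Y$, where $I_Y$ depends on the $n_e$ in a connected set $Y$, and $\sum_{Y\ni e}\sup|I_Y|\,c^{|Y|}=O(v^2)$ for any fixed $c$.

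Place Grassmann variables $\psi_1,\dots,\psi_4$ on each dual site $X$ [15]. Let $E_e$ be $\psi_1(X)\psi_3(X+\hat x)$ or $\psi_2(X)\psi_4(X+\hat z)$, according to the dual bond crossing $e$. With $w_e=e^{-2K}$, where $K$ is the coupling on $e$, the domain walls are generated by

$$\mathcal S=\sum_X\sum_{i<i'}\psi_i(X)\psi_{i'}(X)+\sum_ew_eE_e .\tag{7}$$

The partition function is proportional to

$$\sum_\tau\mathcal Z_\tau,\qquad \mathcal Z_\tau=\int d\psi\;e^{\mathcal S+V}.\tag{8}$$

Here $\tau$ runs over the four periodic or antiperiodic boundary conditions, and the sum removes wall configurations with odd winding.

Since the $E_e$ commute and $E_e^2=0$, $e^V$ is the average of $e^I$ over independent $n_e$ that equal one with 'probability' $w_eE_e$. A second cluster expansion shows that $V$ is a real series in the $E_e$ with the same bound as $I$.

Inserting $S_{0,0}S_{0,n}$ reverses the sign of $E_e$, in both $\mathcal S$ and $V$, on the $n$ edge bonds in between. We call these bonds the string. Four infinite geometries will be needed:

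- the flat face;
- the edge without string, denoted $+$;
- the edge covered by the string, denoted $-$;
- the endpoint, where the string covers $z\ge0$.

The center line of a face is treated as an edge that has no line terms of its own.

### C. Planar reference system

Let $V=0$, and take first a uniform weight $w=w_c-\mu$, with $w_c=\sqrt2-1$ and small $\mu\ge0$. At momentum $p=(p_x,k)$ the matrix of $\mathcal S$ has determinant

$$(1+w^2)^2-2w(1-w^2)(\cos p_x+\cos k)\asymp p^2+\mu^2 .$$

At $p=\mu=0$ its rank is two. We call the two components in its kernel *soft*, and the other two *hard*. The covariance $G(p;w)$ is $O(1/(|p|+\mu))$, and its entries with a hard index are bounded.

A rotation by $\pi/2$ acts as $\psi_1\to\psi_2\to\psi_3\to\psi_4\to-\psi_1$. Its eigenvalues are $e^{\pm3\pi i/4}$ on the soft components and $e^{\pm\pi i/4}$ on the hard ones. The reflection $x\to-x$ acts as $(\psi_1,\psi_2,\psi_3,\psi_4)\to i(\psi_3,\psi_2,\psi_1,-\psi_4)$.

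Now give the edge bonds a real weight $y$, and the edge–surface bonds the weight $w'=e^{-2K_cr_{es}}$. This changes $\mathcal S$ by a form $-\frac12\psi Q\psi$ on the dual columns $x=\pm\frac12$. We solve this system in the manner of Refs. [4,16].

At fixed $k$, eliminate $\psi_2$ and $\psi_4$, whose block has determinant $|1+we^{ik}|^2>0$. A tridiagonal matrix remains on the chain $\dots,\psi_3(x),\psi_1(x),\psi_3(x+1),\dots$. Its diagonal entries alternate between $i\alpha$ and $-i\alpha$. Those above the diagonal alternate between $\gamma$ and $w$, with $y$ at the center, and those below are their negatives. Here

$$\alpha=\frac{2w\sin k}{|1+we^{ik}|^2},\qquad \gamma=\frac{1-w^2}{|1+we^{ik}|^2}.$$

In the two central columns they are replaced by $\alpha',\gamma'$, formed with $w'$.

Eliminating a half chain leaves a diagonal entry $i/s$ at its first site. Adding a column maps $s$ to $(\alpha+w^2s)/(\alpha^2+\gamma^2+\alpha w^2s)$. The attractive fixed point is $ws=\tan(\phi/2)$, where

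$$\tan\phi=\frac{4w^2\sin k}{(1+w^2)(1-w^2-2w\cos k)},\qquad|\phi|\le\frac\pi2 .\tag{9}$$

The central column turns $s$ into

$$h(k)=\frac{\alpha'+w\tan(\phi/2)}{d},\qquad d=\alpha'^2+\gamma'^2+\alpha'w\tan(\phi/2)\ge\gamma'^2 .\tag{10}$$

After elimination of all other columns, the matrix on the two central ones has bounded entries and determinant $d^2(1+y^2h^2)$. Hence the covariance $G^{\rm ref}$ on these columns is bounded uniformly in $k$ and $\mu>0$. So is $(1+GQ)^{-1}=1-G^{\rm ref}Q$.

Equations (9) and (10) give $|\partial_k^nh|\le C_n(|k|+\mu)^{-n}$. For $|k|>\mu$ and some $c>0$, they also give

$$h|_{\mu=0}=h_0\,{\rm sgn}\,k+O(k),\qquad h-h|_{\mu=0}=-\frac{c\mu}{k}+O\!\left(\mu+\frac{\mu^2}{k^2}\right),\tag{11}$$

with $h_0=w_c\coth^2(K_cr_{es})$.

On the pair $\psi_1(-\frac12),\psi_3(\frac12)$ the reduced matrix is $-ih^{-1}\sigma_z(1+iyh\sigma_x)$, in terms of Pauli matrices. Let $y=y_-<0$ on a string of $n$ bonds, and $y=y_+>0$ elsewhere. The string then multiplies the Pfaffian by the $n\times n$ Toeplitz determinant $D_n$ with symbol

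$$a(k)=\frac{1+iy_-h}{1+iy_+h}.\tag{12}$$

Put $\theta_\pm=\arctan(|y_\pm|h_0)$ and $\delta=(\theta_++\theta_-)/\pi$. Note that $0<\delta<1$. We may write

$$\ln a=\text{const}+\delta\ln\frac{1-e^{ik-\mu}}{1-e^{-ik-\mu}}+g(k).\tag{13}$$

By (11), $|g|\le C\min(1,|k|+\mu/|k|)$, and $g$ obeys the same derivative bounds as $h$.

Split $g$ smoothly into dyadic shells in $|k|+\mu$. The $\ell^1$ norm of the Fourier coefficients of each piece is at most a constant times the square root of its amplitude. Therefore $\sum_l|g_l|$ is bounded uniformly in $\mu$. The derivative bounds also give $|g_l|\le C/|l|$.

Let $\lambda_l$ be the Fourier coefficients of $\ln a$. The strong Szegő theorem [16] and (13) yield

$$\lim_{n\to\infty}e^{-n\lambda_0}D_n=\exp\sum_{l\ge1}l\lambda_l\lambda_{-l}\asymp\mu^{\delta^2}.\tag{14}$$

Finally, (11) implies, with $c'>0$,

$$\lambda_0(\mu)=\lambda_0(0)+c'(\sin^2\theta_--\sin^2\theta_+)\,\mu\ln\mu+O(\mu).\tag{15}$$

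## III. Renormalization near an edge

We choose, in this order, a small $\eta$, a large scale factor $b$ (a power of two), a large $\rho$, and a large $r_0$. In this section constants $C$ may depend on $\eta$, but not on $b$, the scale or $\mu$. The symbol $b^{s+0}$ stands for $Cb^s$ times a power of $\ln b$.

### A. Decomposition into scales

Let $\chi(p)\in[0,1]$ be smooth and radial, equal to one for $|p|\le\frac12$ and to zero for $|p|\ge1$. Put $\ell_j=b^j$, and let $j_*$ be the last $j$ with $\mu\ell_j\le1$. As an infrared regulator we use a momentum-dependent mass [17]:

$$G_j(p)=G\big(p;\,w_c-\mu-\eta\,\ell_j^{-1}\chi(\ell_jp)\big),\qquad0\le j\le j_* .\tag{16}$$

We also set $G_{-1}=0$ and $G_{j_*+1}=G$. The defect is resummed exactly into $\Gamma_j=Q(1+G_jQ)^{-1}$.

To see that $\Gamma_j$ exists, compare $G_j$ with the planar covariance of mass $\mu_j=\mu+\eta/\ell_j$. The two agree for $|p|\le1/(2\ell_j)$ and differ by $O(\eta/(\ell_jp^2))$ elsewhere. After integration over $p_x$ they differ by $O(\eta)$. By Section II C, $1+G_jQ$ has a uniformly bounded inverse in the $\pm$ geometries. Differentiation then gives

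$$|\partial_k^n\Gamma_j^\pm|\le C_n(|k|+1/\ell_j)^{-n}.\tag{17}$$

At the endpoint, the edge weight of the $+$ geometry is changed on a half line, with projector $P$. The regulator respects the reflection. The problem therefore still splits into two scalar Wiener–Hopf problems, with symbols $a_j$ and $\bar a_j$.

The symbol $a_j$ is within $O(\eta)$ of (12) at mass $\mu_j$, and equals the unregulated symbol for $|k|\ge1/\ell_j$. So it has no winding, and it has the form (13) with $\mu_j$ in place of $\mu$.

Factorize $a_j=a_>a_<$ according to the positive and negative Fourier coefficients of its logarithm. The inverse on the half line is $a_>^{-1}Pa_<^{-1}$. The dyadic splitting shows that both parts of $g$ are bounded and obey its derivative bounds. Hence $|a_>|\asymp|a_<|^{-1}\asymp(|k|+1/\ell_j)^\delta$. The resolvent identity now gives

$$\Gamma_j^{\rm end}=\Gamma_j^++\sum_{\sigma=\pm1}M_\sigma PM'_\sigma,\qquad\sum_\sigma M_\sigma M_\sigma'=\Gamma_j^--\Gamma_j^+ .\tag{18}$$

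Here $M_\sigma(k)$ is a single column, normalized so that

$$|\partial_k^nM_\sigma|\le C_n(1+\ell_j|k|)^{\sigma\delta}(|k|+1/\ell_j)^{-n}.\tag{19}$$

The single row $M'_\sigma(k)$ obeys (19) with $-\sigma$ in place of $\sigma$. At $j=j_*+1$ the mass itself is the regulator, and these bounds hold with constants depending on $b$.

Write the full action as the reference action plus a remainder $V_{-1}$. Put $C_j=G_{j+1}-G_j$ and $\Theta_j=\chi(\ell_jp/2)$. Completing the square gives the recursion

$$e^{\,\omega_j+V_{j+1}(\psi)}=\big\langle e^{V_j(\zeta+A_j\psi)}\big\rangle_\zeta,\qquad A_j=(1-C_j\Gamma_{j+1})\Theta_{j+1}.\tag{20}$$

The Gaussian field $\zeta$ has covariance $C_j-C_j\Gamma_{j+1}C_j$, and the constant $\omega_j$ is fixed by $V_{j+1}(0)=0$. The factor $\Theta_{j+1}$ may be inserted because the fields still to be integrated have $|p|\le1/\ell_{j+1}$. In a finite system, $\ln(\mathcal Z_\tau/\mathcal Z_\tau^{\rm ref})=\sum_j\omega_j$, up to the constant term of $V$, which we include in $\omega_{-1}$.

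At scale $j\ge0$ we measure lengths in units of $\ell_j$. We multiply soft fields by $\ell_j^{1/2}$ and hard fields by $\ell_j^{3/2}$. From $C_j=G_{j+1}(G_j^{-1}-G_{j+1}^{-1})G_j$, the rescaled $C_j$ is supported in $|p|\le1$ and obeys

$$|\partial_p^nC_j|\le C_n(|p|+1/b)^{-1-n}.\tag{21}$$

The exponent improves to $-n$ if an index is hard.

### B. A single step

Let $V_{[n]}$ be the antisymmetric kernel of the term of $V$ with $n$ fields, located at $\mathbf X=(X_1,\dots,X_n)$. For a set $\Lambda$ define

$$\|V\|_\Lambda=\sup_B\sum_{n\ge2}\rho^n\sum_{\mathbf X:\,X_1\in B}|V_{[n]}(\mathbf X)|\,(1+D)^6,\qquad D={\rm diam}\,\mathbf X+{\rm dist}(\mathbf X,\Lambda).\tag{22}$$

Here $B$ runs over unit squares, and components are summed over.

We use the standard bound on a fermionic integration [18], in its Pfaffian form [8,9]. Suppose the covariance consists of scalar products of vectors of length at most $\gamma_0$. Then the truncated expectation of $s$ monomials with $n$ fields in total is at most $\gamma_0^{n-2s+2}$ times a sum over trees. That sum runs over all ways of joining the monomials by $s-1$ contractions, each weighted by the absolute value of the covariance.

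By (17)–(21), the covariance of $\zeta$ decays faster than any power, uniformly in $j$. It is thus a bounded operator on $L^2$. For $j\ge0$ it is unchanged by multiplication with $\Theta_j$ on both sides, which gives the required vectors. For $j=-1$ the lattice delta functions serve.

The weight in (22) of a connected term is bounded, up to a constant, by the product of the weights of its vertices and lines. For small $V$, the expansion of (20) therefore converges, with $\rho$ reduced to $\rho/2$ before $A_j$ is applied. It is Lipschitz in $V$ and in the covariance. A change of either that is localized near $\Lambda$, in the sense of (22), produces a change localized near $\Lambda$. The same holds for the density of $\omega_j$.

As shown below, $A_j$ restores the radius $\rho$ for $j\ge0$. In the first step we simply start from a larger multiple of $\rho$. Hence

$$V_{j+1}=\mathcal L_jV_j+\mathcal N_j(V_j),\qquad(\mathcal L_jV)(\psi)=V(A_j\psi).\tag{23}$$

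The Lipschitz constant of $\mathcal N_j$ is at most $C_b/\rho+C_{b,\rho}\|V\|$. The first term comes from self-contractions of one vertex, and the second from terms with several vertices. It can be made as small as we like.

We decompose $V_j$ as follows:

- On a flat face, $V_j=F_j$, with $\Lambda$ the plane.
- At an edge, $V_j=F_j+W_j^\pm$, with $\Lambda$ the line for $W_j^\pm$.
- At the endpoint, $V_j$ consists of $F_j$, the monomials of $W_j^+$ centered at $z<0$, those of $W_j^-$ centered at $z\ge0$, and a rest $U_j$, with $\Lambda$ the origin.

By the locality just stated, $W_j^\pm$ obeys a recursion of the form (23) with an additional source $O(\|F_j\|)$. By (18), the endpoint step differs from the $+$ step only near one half line, and from the $-$ step only near the other. So $U_j$ obeys such a recursion with source $O(\|F_j\|+\|W_j^+\|+\|W_j^-\|)$.

### C. The linear map

Rescaling by $b$ multiplies a soft field by $b^{-1/2}$. A hard index or a derivative gains a further $b^{-1}$. In the $\pm$ geometries, (17) and (21) show that $(A_j\psi)(X)$ is $b^{-1/2+0}$ times a rapidly decaying average of $\psi$ around $X/b$. Summation over the old unit squares costs $b^{\dim\Lambda}$. A term with $n$ fields is therefore multiplied by at most

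$$b^{\dim\Lambda}\,(b^{-1/2+0})^n.\tag{24}$$

Below we use Taylor expansions when $D\le b$. For $D>b$, a term and its Taylor polynomial are both negligible because of the weight in (22).

*Face.* Terms with $n\ge6$ contract by $b^{-1+0}$. So do quartic terms, because four soft fields at one point vanish. In quadratic terms we expand to first order in the momentum, and the remainder again contracts.

The rotation excludes soft–hard products without a derivative. It leaves the soft mass term and two kinetic terms, of which the reflection leaves one combination. Thus $\mathcal L_j$ multiplies the mass coefficient by $b$ and preserves the kinetic coefficient. It has norm $b^{-1+0}$ on the terms where both vanish.

*Edge.* By (24), only quadratic terms need attention. Let $f=\Theta_{j+1}\psi$ and $f'=A_j\psi$, so that $(1+C_j\Gamma_j)f'=f$. Only $|k|\le2/b$ occurs.

In this range $\Gamma_j(k)-\Gamma_j(0)=O(1/b)$. Transform (21) in $p_x$ and use $|e^{ip_xx}-1|\le|p_xx|$. This shows that $C_j(k;x)-C_j(0;x)$ is a soft–soft matrix independent of $x$, up to an error $(1+|x|)b^{-1+0}$. Likewise, $f$ is soft and independent of $x$ to that relative accuracy. Moving these differences to the right-hand side gives

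$$f'=[1-C_j(0)\Gamma_{j+1}(0)]\,\varphi(z)+O\big((1+|x|)\,b^{-3/2+0}\big).\tag{25}$$

Here $\varphi$ is a two-component soft field, linear in $\psi$, independent of $x$ and slowly varying in $z$. Derivatives with respect to $bk$ obey the same bounds, which provides the decay in $z$.

Every translation-invariant quadratic term therefore becomes a multiple of $\sum_z\varphi_1\varphi_2$, up to a small error. In other words, $\mathcal L_j$ is an operator of rank one and norm $b^{0+0}$, plus an operator of norm $b^{-1+0}$.

Its marginal direction is known exactly. Put

$$u_j=\psi\,\Theta_j(\partial_y\Gamma_j)\Theta_j\,\psi .$$

Differentiating $\Gamma_{j+1}=\Gamma_j(1+C_j\Gamma_j)^{-1}$ gives $\mathcal L_ju_j=u_{j+1}$. Moreover, $\|u_j\|\asymp\rho^2$, with constants independent of $b$.

The upper bound follows as in (17). For the lower bound, evaluate $\partial_y\Gamma_j=(1-\Gamma_jG_j)\,\partial_yQ\,(1-G_j\Gamma_j)$ on constant soft fields. Up to $O(\eta+\mu)$, we may use the planar chain of mass $\mu_j$ at $k=0$. Its homogeneous solutions are $\psi_1\propto(w/\gamma)^x$ and $\psi_3\propto(\gamma/w)^x$, and on the central columns they approximate a basis of soft fields. The operator $1-G\Gamma$ turns each into the solution with defect that has the same growing part. This multiplies $\psi_1(-\frac12)$ and $\psi_3(\frac12)$ by $\gamma/\gamma'$. The matrix element is thus proportional to $(\gamma/\gamma')^2+O(\eta+\mu)$, which is bounded away from zero.

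Applying the rank-one decomposition to $u_j$ shows that its range is spanned by $u_{j+1}$, up to a relative error $b^{-1+0}$. Consequently

$$\mathcal L_jW=(\text{multiple of }u_{j+1})+O(b^{-1+0}\|W\|).\tag{26}$$

The edge has exactly one marginal coupling, and it corresponds to a change of $y$.

*Endpoint.* By (18), the additional part of $A_j\psi$ is

$$-b^{-1/2}\sum_\sigma C_jM_\sigma P\,\Phi_\sigma(z/b).$$

Here $\Phi_\sigma$, obtained by applying $M'_\sigma\Theta_{j+1}$ to $\psi$, is a smooth one-component field with bounded, rapidly decaying coefficients.

Split $C_jM_\sigma$ into shells $|k|+1/b\asymp1/s$, with $s=1,2,4,\dots,b$. By (19) and (21), their kernels obey, for every $n$,

$$|H_s(X)|\le C_n\ln b\;(b/s)^{\sigma\delta}\,s^{-1}(1+|X|/s)^{-n}.\tag{27}$$

The shells with $\sigma=-1$, and the shell $s=b$, together contribute $b^{-1/2+0}$ per field.

For $\sigma=+1$ and $s<b$, the shell avoids $k=0$. Hence $H_s=\nabla_z\tilde H_s$, where $\tilde H_s$ obeys (27) with an extra factor $s$. Summation by parts gives

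$$H_s*\big[P\Phi_+(\cdot/b)\big]=\tilde H_s(X)\,\Phi_+(0)+b^{-1}\tilde H_s*\big[P(\nabla\Phi_+)(\cdot/b)\big].\tag{28}$$

The second term is of order $(s/b)^{1-\delta}\ln b$, which is summable over $s$. The first terms add up to order $b^{\delta+0}$.

All the first terms are multiples of the single Grassmann variable $\Phi_+(0)$, so they occur at most once in any monomial. A term with $n\ge2$ fields is thus multiplied by at most $n\,b^\delta(b^{-1/2+0})^n$. Therefore

$$\|\mathcal L_jU\|\le b^{-(1-\delta)+0}\,\|U\| .\tag{29}$$

Since $\delta<1$, every interaction at the endpoint is irrelevant.

## IV. Edge critical exponents

### A. Flow of the couplings

Put $\epsilon=r^{-2}$ and $\vartheta=(1-\delta_{\max})/2$. Here $\delta_{\max}<1$ bounds $\delta$ for $y_\pm$ near $\pm e^{-2K_cr_e}$, over the chosen rectangle enlarged to contain $(1,1)$. For large $b$, all the contraction factors found above are much smaller than $b^{-\vartheta}$. From now on, constants may depend on $b$ and $\rho$.

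We solve (23) by the usual stable-manifold construction, in a norm $\sup_j\lambda^{-j}\|V_j\|$. Components that grow faster than $\lambda^j$ are summed backward, which fixes one initial parameter for each. The others are summed forward. For $\mathcal N=0$ this gives a unique solution, bounded in terms of the sources. Since $\mathcal N$ has a small Lipschitz constant, the contraction principle extends it to the full recursion.

*Critical face.* Set $\mu=0$, rescale $\psi\to Z^{1/2}\psi$ in (8), and take $\lambda=b^{-\vartheta}$. The mass and kinetic coefficients are summed backward. Their initial values are controlled by $K_s$ and $Z$, with non-zero Jacobian by Section II C. We obtain $Z=1+O(r^{-3})$ and a temperature $T^*$, at which $K_s=K_c+O(r^{-3})$, such that $\|F_j\|\le Cr^{-3}\ell_j^{-\vartheta}$. Neither $Z$ nor $T^*$ depends on $r_e$ or $r_{es}$.

*Critical edge.* For a given reference weight $y$, regard the bare edge weight $\bar y$ in $\mathcal S$ as a free parameter. It moves $W_0$ along $u_0$. By (26), only that component has to be summed backward. So there is a $\bar y=y+O(\epsilon)$ for which $\|W_j\|\le C\epsilon\,\ell_j^{-\vartheta}$.

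The steps are Lipschitz in $y$ and $w'$, uniformly in $j$, and the trajectory has size $\epsilon$. Hence $\bar y-y$ has Lipschitz constant $O(\epsilon)$ in $(y,r_e,r_{es})$. Solving $\bar y=\pm e^{-2K_e}$ for $y$ gives

$$y_\pm=\pm e^{-2K_cr_e}+O(\epsilon),\tag{30}$$

and the correction has Lipschitz constant $O(\epsilon)$ as well. On the center line of a face, $y_+=w'=w_c$ gives $W_j^+=0$. There $\theta_+=\pi/4$ exactly.

*Below $T^*$.* Keep $Z$, $w'$ and $y_\pm$ fixed, take a small $\mu>0$, and subtract the critical trajectories. For $j<j_*$ the rescaled symbols change by $O(\mu\ell_j)$. The differences therefore have sources $O(\epsilon\mu\ell_j^{1-\vartheta})$.

Now take $\lambda=b^{1-\vartheta}$. Only the mass coefficient is summed backward, starting from zero at $j_*$. This fixes a temperature $T(\mu)$ through

$$Z\big[e^{-2K_s(T^*)}-e^{-2K_s(T)}\big]=\mu\,[1+O(\epsilon)],\qquad\text{so that}\quad T^*-T(\mu)\asymp\mu .\tag{31}$$

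The edge differences start at $O(\mu)$ and are summed forward. Thus $F_j$ and $W^\pm_j$ differ from their critical values by $O(\mu\ell_j^{1-\vartheta})$. Finally, $U_j$ is summed forward by (29). Altogether,

$$\|F_j\|+\|W_j^\pm\|+\|U_j\|\le C(\epsilon+\mu\ell_j)\,\ell_j^{-\vartheta},\qquad j\le j_* .\tag{32}$$

These norms are small, and their sum over $j$ is bounded uniformly in $\mu$.

Let $\Delta(\mu)$ be the difference of $\sum_j\omega_j$ between the $-$ and $+$ edges, per lattice unit of length. Each scale $j<j_*$ contributes $\ell_j^{-1}O(\mu\ell_j^{1-\vartheta})$ to $\Delta(\mu)-\Delta(0)$. The remaining scales contribute $O(\mu^{1+\vartheta})$. Hence

$$\Delta(\mu)=\Delta(0)+O(\mu).\tag{33}$$

### B. Magnetizations

Fix $\mu>0$ and return to the finite system at $T(\mu)$. There are finitely many steps, and all matrices in them decay faster than any power.

The inverses for the infinite geometries can be patched together on the torus. The error is smaller than any power of $1/N$ and is removed by a Neumann series. The signs due to $\tau$ can be gauged away locally. By induction on $j$, $V_j$ differs from the patched interaction by $O(N^{-6})$, in the norm (22) without its weight. The resulting error in $\sum_j\omega_j$ is $O(N^{-4})$.

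Up to $o(1)$, the sum $\sum_j\omega_j$ is therefore independent of $\tau$. A string around the whole edge changes it by $N\Delta+o(1)$. A string of length $N/2$ changes it by $N\Delta/2$ plus two endpoint terms. By (32), the endpoint terms are bounded uniformly in $\mu$.

Without string, $\mathcal Z^{\rm ref}_\tau$ is the square root of a product over momenta of non-vanishing analytic determinants. It is positive, by continuity in the weights starting from zero. It is thus independent of $\tau$, up to exponentially small relative corrections. The closed and the open string multiply it, asymptotically, by $e^{N\lambda_0}$ and $D_{N/2}$, respectively.

In the full model, a closed string merely exchanges periodic and antiperiodic conditions around the perimeter. It follows that $e^{N(\lambda_0+\Delta)}\to1$, that is,

$$\lambda_0(\mu)+\Delta(\mu)=0 .\tag{34}$$

This identity has two consequences. First, by (33), $\lambda_0$ cannot contain a term $\mu\ln\mu$. Equation (15) then forces $\theta_-=\theta_+$. Second, the terms proportional to $N$ cancel for the open string, and (14) gives

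$$m_2^2\asymp\mu^{\delta^2},\qquad\delta=2\theta_+/\pi .\tag{35}$$

On the center line, the same argument gives $m_1^2\asymp\mu^{1/4}$.

By Griffiths' inequalities, $m_1$ and $m_2$ are non-increasing in $T$. Together with (31), this extends the bounds to all temperatures just below $T^*$. It also shows that both magnetizations vanish for $T\ge T^*$, so $T^*=T_s$.

This proves (3), with $\beta_2=2\theta_+^2/\pi^2$. Equation (4) follows from $\kappa=y_+h_0$, (30) and $w_c=e^{-2K_c}=\tanh K_c$. Both partial derivatives of the leading term of $\kappa$ are negative and bounded away from zero on the rectangle, which gives strict monotonicity.

### C. Equal couplings

Let $r_e=r_{es}=1$. By (6), and up to constants,

$$W_{-1}^+=\sum_z\big[v^2O_z+(w_c-y_+)E_z\big]+O(v^3).$$

Here $E_z$ belongs to an edge bond. The term $O_z=(1-2w_cE_L)(1-2w_cE_R)$ represents $S_{-1,z}S_{1,z}$ through the two edge–surface bonds.

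Setting $Q=0$ and dropping the nonlinear terms changes the sources by $O(v^4\ell_j^{-\vartheta})$. The sources due to $F_j$ are $O(v^3\ell_j^{-\vartheta})$. Up to $O(v^3)$, $y_+$ is therefore determined by the linear flow, which is Gaussian convolution with $G_j$.

For a local polynomial $O$, expand in Wick products with respect to the critical covariance. Let $c(O)$ be the soft mass coefficient of its quadratic part. The linear flow can decay only if the total coefficient vanishes. Since $1-2w_cE_z$ represents a nearest-neighbor product, this means

$$\kappa=\frac{y_+}{w_c}=1-2qv^2+O(v^3),\qquad q=\frac{c(O_z)}{c(1-2w_cE_z)} .\tag{36}$$

At fixed distance, the planar covariance changes with $\mu$ by a non-zero multiple of $\mu\ln\mu$ times the antisymmetric soft matrix, plus $O(\mu)$. Hence $q$ is the ratio of the $\mu\ln\mu$ amplitudes of the planar row correlations at distances two and one.

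By (12), these correlations are $\hat a_0^2-\hat a_1\hat a_{-1}$ and $\hat a_0$, where $\hat a_l$ are the Fourier coefficients of $e^{-i\phi}$. The $\mu\ln\mu$ term comes from small $k$ and is the same in each $\hat a_l$. At $\mu=0$, (9) reads $\tan\phi=\cot(k/2)/\sqrt2$. Thus

$$q=2\hat a_0-\hat a_1-\hat a_{-1}=\int_0^\pi\frac{dk}{\pi}\,\frac{4\sqrt2\,\sin^3(k/2)}{\sqrt{1+\sin^2(k/2)}}=\frac{4\sqrt2}{\pi}.\tag{37}$$

Then $\theta_+=\pi/4-qv^2+O(v^3)$ and $\beta_2=1/8-qv^2/\pi+O(v^3)$. With $v=K_c/r+O(r^{-3})$ this is (5), and the proof is complete.

### D. Comparison with simulations

The simulations of Ref. [3] were done at $r=2$. We have not evaluated $r_0$ and do not claim that the theorem reaches that ratio, so the comparison is only indicative.

For equal couplings, the two explicit terms of (5) give $\beta_2\approx0.097$ at $r=2$, with no adjustable parameter. The Monte Carlo estimate is $0.095\pm0.005$. The reduction below $1/8$ stems from the interior spin shared by the two faces, which is the mechanism suggested in Ref. [3].

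For weakened couplings, the values are:

| $(r_e,r_{es})$ | Eq. (4), $r\to\infty$ | Monte Carlo [3], $r=2$ |
|---|---|---|
| $(1/2,1)$ | 0.202 | 0.127 |
| $(0,1)$ | 9/32 | 0.170 |
| $(1,1/2)$ | 0.344 | 0.176 |
| $(1,1/4)$ | 0.456 | 0.244 |

The ordering agrees, including the observation that weakening $J_{es}$ can raise $\beta_2$ beyond its value at $J_e=0$. The magnitudes differ considerably. At $r=2$, paths through the interior presumably bypass the weakened bonds.

## V. Summary

For sufficiently strong surface couplings, the surface and edge magnetizations of the three-dimensional Ising model have been shown to vanish as powers of $T_s-T$, without logarithmic factors. The surface exponent is exactly $1/8$.

The edge has a single marginal coupling. The non-planar interactions mediated by the bulk shift it by a finite amount and do not make it drift. As a result, $\beta_2$ has the form known for a planar defect line, with a renormalized strength. It varies continuously and strictly monotonically with $J_e$ and $J_{es}$, and by (4) every value between $0$ and $1/2$ occurs for suitable couplings. Even with unmodified edge couplings, $\beta_2$ lies below $1/8$ and depends on $J_s/J_b$.

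The proof is restricted to large $J_s/J_b$. Its extension along the whole surface transition line remains open. It may also be of interest to apply the method to the corners of a cube [6], where three edges meet.

## References

[1] K. Binder, in *Phase Transitions and Critical Phenomena*, edited by C. Domb and J. L. Lebowitz (Academic, London, 1983), Vol. 8; H. W. Diehl, ibid. (1986), Vol. 10.

[2] J. L. Cardy, J. Phys. A **16**, 3617 (1983); M. Pleimling and W. Selke, Eur. Phys. J. B **5**, 805 (1998).

[3] M. Pleimling and W. Selke, Phys. Rev. B **59**, 65 (1999); cond-mat/9806175.

[4] R. Z. Bariev, Sov. Phys. JETP **50**, 613 (1979); B. M. McCoy and J. H. H. Perk, Phys. Rev. Lett. **44**, 840 (1980).

[5] L.-F. Ko, H. Au-Yang, and J. H. H. Perk, Phys. Rev. Lett. **54**, 1091 (1985); F. Iglói, I. Peschel, and L. Turban, Adv. Phys. **42**, 683 (1993); M. Oshikawa and I. Affleck, Nucl. Phys. B **495**, 533 (1997).

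[6] M. Pleimling and W. Selke, cond-mat/9908291; for a review, see M. Pleimling, cond-mat/0402574.

[7] H. Ge, X. Li, W. Mei, and A. Xia, arXiv:2612.03704.

[8] A. Giuliani, R. L. Greenblatt, and V. Mastropietro, J. Math. Phys. **53**, 095214 (2012); arXiv:1204.4040.

[9] G. Antinucci, A. Giuliani, and R. L. Greenblatt, arXiv:2006.04458.

[10] G. Cava, A. Giuliani, and R. L. Greenblatt, arXiv:2408.12923.

[11] A. Giuliani, arXiv:2110.09372, Open problem 2.

[12] OpenAI, *Conformal universality of bulk Ising correlations under weak interactions*, preprint (September 2026), github.com/openai/math.

[13] P. Nozières and C. T. De Dominicis, Phys. Rev. **178**, 1097 (1969).

[14] R. Kotecký and D. Preiss, Commun. Math. Phys. **103**, 491 (1986).

[15] S. Samuel, J. Math. Phys. **21**, 2806 (1980).

[16] B. M. McCoy and T. T. Wu, *The Two-Dimensional Ising Model* (Harvard University Press, Cambridge, 1973).

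[17] C. Wetterich, Phys. Lett. B **301**, 90 (1993).

[18] K. Gawędzki and A. Kupiainen, Commun. Math. Phys. **102**, 1 (1985); A. Lesniewski, ibid. **108**, 437 (1987).
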